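# Extension of tensors on log canonical pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every covariant tensor on the smooth locus of a log canonical variety extends to a log resolution with logarithmic poles. The same holds for orbifold tensors of a log canonical pair, on any ramified cover. Over the klt locus, fractional poles suffice, uniformly in the degree and in the cover. It follows that adapted differential forms of every degree extend to resolutions and have functorial pull-backs, which answers a question of Kebekus and Rousseau for algebraic varieties. A dual argument shows that differential operators preserve the multiplier ideal, so a $D$-simple normal $\mathbb Q$-Gorenstein variety is klt.

## 1. Introduction

All varieties are algebraic and defined over $\mathbb C$. A *pair* $(X,\Delta)$ is a normal variety with a $\mathbb Q$-divisor $\Delta=\sum b_DD$, where $0\le b_D\le1$. We use the terminology of [KM] and write $\operatorname{Nklt}$ for the locus where $(X,\Delta)$ is not klt. A *quasi-cover* $\gamma\colon Y\to X$ is a dominant quasi-finite morphism from a normal variety.

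At a general point of a prime divisor $D=\{t=0\}$, the orbifold cotangent bundle of $(X,\Delta)$ has the frame
$$t^{-b_D}dt,\ dx_2,\dots,dx_n .$$
A rational tensor $\sigma\in\Omega_{\mathbb C(Y)}^{\otimes m}$ is *adapted* if its coefficients in these frames have no pole along any prime divisor of $Y$. Adapted tensors form a sheaf $\mathcal T^m(X,\Delta,\gamma)$ on $Y$, and the alternating ones form the sheaf $\Omega^{[m]}_{(X,\Delta,\gamma)}$. We omit $\gamma$ when it is the identity.

If $\gamma^*\Delta$ is integral, these are the reflexive tensor and exterior powers of the usual sheaf of adapted differentials [CP, KR, Nú]. Sections of $\mathcal T^m(X,0)$ are just tensors on the smooth locus of $X$.

### Previous results

Greb, Kebekus, Kovács and Peternell [GKKP] proved that reflexive differential forms on an lc pair extend to log resolutions, with logarithmic poles over $\operatorname{Nklt}$. Kebekus and Schnell [KS] proved extension for rational singularities.

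These theorems do not apply to adapted forms, because the cover $Y$ need be neither lc nor rational. For Campana's $\mathcal C$-pairs, whose coefficients have the form $1-1/k$ with $k\in\mathbb N\cup\{\infty\}$, the following was known.

* Kebekus and Rousseau [KR, §5] constructed pull-backs of adapted forms for locally uniformizable pairs. They asked whether pull-backs exist for klt pairs [KR, Question 15.1].
* Núñez [Nú] proved extension of adapted **1-forms** on klt pairs.
* Kebekus, Rousseau and Touzet [KRT, Theorem 1.6] proved extension of adapted **1-forms** on dlt pairs.

For tensors that are not alternating, extension without poles already fails at an $A_1$-singularity, where $du\otimes du=dt\otimes dt/4t$ for $t=u^2$; see also [GKKP, §3]. Extension with logarithmic poles is classical for quotient singularities; see Miyaoka [Mi] for surfaces.

### New results

**Theorem A.** *Let $(X,\Delta)$ be an lc pair and $\pi\colon\tilde X\to X$ a log resolution. There is a boundary*
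$$\tilde\Delta=\pi_*^{-1}\Delta+\sum_{E\ \mathrm{exceptional}}\Big(1-\frac1{k_E}\Big)E,\qquad k_E\in\mathbb N\cup\{\infty\},$$
*with $k_E<\infty$ whenever $\pi(E)\not\subset\operatorname{Nklt}$, such that*
$$\pi_*\mathcal T^m(\tilde X,\tilde\Delta)=\mathcal T^m(X,\Delta)\qquad\text{for all }m .$$
*The same $\tilde\Delta$ works for every quasi-cover $Y\to X$: adapted tensors on $Y$ pull back to $\tilde\Delta$-adapted tensors on the normalized main component of $Y\times_X\tilde X$.*

In particular, if $X$ is lc and $\Sigma$ is the exceptional divisor of $\pi$, then $\pi_*\big(\Omega^1_{\tilde X}(\log\Sigma)^{\otimes m}\big)$ is reflexive for every $m$. To my knowledge this is new even for canonical singularities.

The hypotheses are optimal. A local generator of $\mathcal O_X(m(K_X+\Delta))$ is an adapted tensor, and it is $\tilde\Delta$-adapted along $E$ exactly when the log discrepancy of $E$ is at least $1/k_E$. So, for $K_X+\Delta$ $\mathbb Q$-Cartier, such a boundary $\tilde\Delta$ exists if and only if $(X,\Delta)$ is lc. It can be chosen klt if and only if $(X,\Delta)$ is klt.

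In the next three statements, $(X,\Delta)$ is lc and $\gamma\colon Y\to X$ is any quasi-cover.

**Corollary B.** *Let $\mu\colon\tilde Y\to Y$ be a resolution on which the preimage of $\operatorname{Nklt}$ is an snc divisor $\tilde\Sigma$. Then for every $p$,*
$$\Omega^{[p]}_{(X,\Delta,\gamma)}\subset\mu_*\Omega^p_{\tilde Y}(\log\tilde\Sigma).$$
*In particular, on a klt pair all adapted forms extend without poles.*

**Theorem C.** *Let $Z$ be smooth, $\Sigma\subset Z$ a reduced snc divisor, and $\varphi\colon Z\to Y$ a morphism with $(\gamma\varphi)^{-1}(\operatorname{Nklt})\subset\Sigma$. There are canonical maps*
$$\varphi^*\Omega^{[p]}_{(X,\Delta,\gamma)}\to\Omega^p_Z(\log\Sigma).$$
*They agree with the usual pull-back on Kähler forms, respect wedge products, and are functorial in $(Z,\Sigma)$.*

Here $\varphi(Z)$ may lie in the singular locus of $Y$.

**Corollary D** (Bogomolov–Sommese vanishing on covers). *Assume that $X$ is projective and $\gamma$ is finite. Let $\mathcal L\subset\Omega^{[p]}_{(X,\Delta,\gamma)}$ have rank one, and let $\mathcal L_m$ be the saturated image of $\mathcal L^{\otimes m}$ in $\mathcal T^{mp}(X,\Delta,\gamma)$. Then the rational map defined by $H^0(Y,\mathcal L_m)$ has image of dimension at most $p$.*

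For $\mathcal C$-pairs and $\gamma=\mathrm{id}$ this is Graf's theorem [Gr1]. For covers, compare [KR, Question 15.6].

**Theorem E.** *Let $X=\operatorname{Spec}R$ be a normal variety with $K_X$ $\mathbb Q$-Cartier. Every $\mathbb C$-linear differential operator on $R$ preserves the multiplier ideal $\mathcal J(X)$. In particular, if $R$ is a simple module over its ring of differential operators, then $X$ is klt.*

Mallory [Ma] proved the last assertion for graded rings generated in degree one with an isolated singularity. It is a characteristic zero counterpart of Smith's theorem [Sm] that $D$-simple $F$-pure rings are strongly $F$-regular. The recent preprint [Ki] also concerns $D$-simplicity and klt type; I have not compared its results with Theorem E.

### Method

As in [GKKP] and in Graf's proof [Gr2] of the logarithmic extension theorem, we factor a resolution by the minimal model program and study the leading term of a pole along each contracted divisor. We replace Bogomolov–Sommese vanishing, which sees only forms, by slope inequalities derived from Campana–Păun [CP], which pass to tensor powers.

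Two further ingredients are needed. A non-archimedean maximum principle (§4) gives adjunction for tensors with arbitrary boundary coefficients. The strict negativity of an Atiyah extension gives the uniform bound in the klt case. Slopes of such extensions on Kollár components are also used in [XZG], to bound vanishing orders of forms.

## 2. Weights

Let $K=\mathbb C(X)$ and $n=\dim X$. Let $E$ be a prime divisor on a normal model of $K$, with local ring $R_E$. *Coordinates at $E$* consist of a uniformizer $t$ and elements $x_2,\dots,x_n\in R_E$ lifting a transcendence basis of $\mathbb C(E)$.

Fix $b\in[0,1]\cap\mathbb Q$ and an extension $v$ of $\operatorname{ord}_E$ to $\bar K$, with valuation ring $O_v$. The lattice with basis $t^{-b}dt,dx_2,\dots,dx_n$ equals
$$O_v\,\Omega_{R_E}+t^{1-b}O_v\,\Omega_{R_E}(\log E),$$
so it does not depend on the coordinates. We call its bases *orthonormal frames*. The *weight* of a tensor is the minimum of $v$ on its coefficients in such a frame.

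For $\sigma\in\Omega_K^{\otimes m}$ we denote the weight by $\nu_{E,b}(\sigma)$, and we put $\nu_E=\nu_{E,1}$. Thus $\nu_E(\sigma)\ge0$ means that $\sigma$ is logarithmic along $E$. Weights are nondecreasing in $b$ and additive on tensor products.

Let $L/K$ be finite and let $E'$ be a prime divisor on a model of $L$. Then $\operatorname{ord}_{E'}|_K=e\operatorname{ord}_E$ for a divisor $E$ and an integer $e\geq 1$. Choosing $v$ to extend $\operatorname{ord}_{E'}/e$ gives a weight $\nu_{E'/E,b}$ on $\Omega_L^{\otimes m}$. A tensor on $Y$ is adapted if $\nu_{D'/D,b_D}\ge0$ for all prime divisors $D'\subset Y$.

The forms $dt/t,dx_2,\dots,dx_n$ are also a basis of $\Omega_{R_{E'}}(\log E')$. This gives two facts.

* **(W1)** If $1-b'=e(1-b)\le1$, then $\nu_{E',b'}=e\,\nu_{E'/E,b}$. In particular, $\nu_{E'}=e\,\nu_{E'/E,1}$.
* **(W2)** A $p$-form with $\nu_{E'/E,b}\ge0$ is logarithmic along $E'$. If $b<1$, it is regular along $E'$, because the coefficients of the terms containing $dt/t$ vanish there.

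The next lemma reduces questions on covers to questions about tensors of higher degree on $X$.

**Lemma 2.1.** *Let $X$ be affine, $\sigma$ an adapted $m$-tensor on a quasi-cover $Y$, and $y\in Y$ a scheme point. After multiplying $\sigma$ by a unit of $\mathcal O_{Y,y}$, the tensors*
$$p_j=\sum_g(g\sigma)^{\otimes j},\qquad j\ge1,$$
*lie in $H^0(X,\mathcal T^{mj}(X,\Delta))$. Here $g$ runs over the $K$-embeddings $\mathbb C(Y)\to\bar K$.*

*Moreover, let $v$ be as above and let $e_I$ be a tensor product of $m$ elements of a frame. If the coefficient of $e_I^{\otimes j}$ in $p_j$ has $v\ge0$ (respectively $v>0$) for all $j$, then so does the coefficient of $e_I$ in each $g\sigma$.*

*Proof.* By Zariski's main theorem, $Y$ is open in the normalization $\bar Y$ of $X$ in $\mathbb C(Y)$. The tensor $\sigma$ fails to be adapted along only finitely many prime divisors of the affine variety $\bar Y$, and none of them contains $y$. Multiply $\sigma$ by a regular function that vanishes to high order on these divisors and does not vanish at $y$. Then $\sigma$ is adapted on $\bar Y$, so the Galois-invariant tensors $p_j$ are adapted on $X$.

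If $c_g$ is the coefficient of $e_I$ in $g\sigma$, then the coefficient of $e_I^{\otimes j}$ in $p_j$ is $\sum_g c_g^j$. By Newton's identities, the elementary symmetric functions of the $c_g$ have $v\ge0$ (respectively $v>0$). Hence so do the $c_g$. ∎

## 3. Slopes

Let $F$ be a normal projective variety of dimension $d\ge1$ with an ample divisor $H$. Write $\deg P=P\cdot H^{d-1}$ for a divisor $P$.

A *weighted sheaf* $\mathcal M$ on $F$ is a finite-dimensional $\mathbb C(F)$-vector space together with a weight
$$\nu_P\Big(\sum g_ie_i\Big)=\min_i(\operatorname{ord}_Pg_i+c_i)$$
for each prime divisor $P$. The basis $(e_i)$ and the numbers $c_i\in\mathbb Q$ may depend on $P$, but one fixed basis with all $c_i=0$ must work for almost all $P$. Subspaces, quotients, duals and tensor products inherit weights. We put $\deg\mathcal M=\sum_P\nu_P(s)\deg P$ for any nonzero $s\in\det\mathcal M$.

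Take a Galois cover of $F$ whose ramification indices clear the denominators of the $c_i$. There the vectors of nonnegative weight form an equivariant reflexive sheaf. Subspaces of $\mathcal M$ correspond to saturated invariant subsheaves, and the Harder–Narasimhan filtration is invariant. So the usual slope theory applies (see [CP, §2]). In particular, $\mu_{\max}$ and $\mu_{\min}$ are additive on tensor products, and
$$\sum_P\nu_P(s)\deg P\le\ell\,\mu_{\max}(\mathcal M)\qquad\text{for }0\ne s\in\mathcal M^{\otimes\ell}.\tag{3.1}$$

For a boundary $B=\sum b_PP$, let $\Omega(F,B)$ be the space $\Omega_{\mathbb C(F)}$ with the weights $\nu_{P,b_P}$. Its degree is $\deg(K_F+B)$.

Given also a $\mathbb Q$-divisor $N=\sum n_PP$, define the *Atiyah extension* $\mathcal A(F,B,N)$ as follows. Its underlying space is $\Omega_{\mathbb C(F)}\oplus\mathbb C(F)\lambda$. An orthonormal frame at $P$ consists of one for $\Omega(F,B)$ together with $\lambda-n_P\,dy/y$, where $y$ is a uniformizer at $P$. Thus $\mathcal A(F,B,N)$ contains $\Omega(F,B)$, with trivial quotient of rank one.

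We use two theorems of Campana and Păun. Let $\alpha$ be a movable class on a projective manifold $W$.

* [CP, Theorem 1.1]: A foliation on $W$ with $\mu_{\alpha,\min}>0$ has algebraic leaves.
* [CP, Theorem 1.3]: If $(W,B_W)$ is an snc pair with $K_W+B_W$ pseudoeffective, then every quotient of its orbifold cotangent bundle has nonnegative $\alpha$-degree.

Parts (b) and (c) of the next proposition are orbifold variants of results of Ou [Ou].

**Proposition 3.1.** *Let $(F,B)$ be lc.*

(a) *If $K_F+B$ is pseudoeffective, then $\mu_{\min}\,\Omega(F,B)\ge0$.*

(b) *If $-(K_F+B)$ is nef, then $\mu_{\max}\,\Omega(F,B)\le0$.*

(c) *If $(F,B)$ is klt and $-(K_F+B)$ is ample, then $\mu_{\max}\,\Omega(F,B)<0$.*

(d) *If, in addition to the assumptions of (c), $\deg N\ne0$, then $\mu_{\max}\,\mathcal A(F,B,N)<0$.*

*Proof.* (a) Take a log resolution $W\to F$. Let $B_W$ be the strict transform of $B$ plus the reduced exceptional divisor, and let $\alpha$ be the pull-back of $H^{d-1}$. Then $K_W+B_W$ is pseudoeffective and the exceptional divisors have $\alpha$-degree zero. Apply [CP, Theorem 1.3].

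(b) For rational $\eta>0$, Bertini's theorem gives $B'\ge B$ with $(F,B')$ lc and $K_F+B'\sim_{\mathbb Q}\eta H$. By (a), every subspace $S$ satisfies $\deg_BS\le\deg_{B'}S\le\eta H^d$. Let $\eta\to0$.

(c) Suppose that the maximal destabilizing subspace $S$ has degree $0$. It is a proper subspace, since $\deg\Omega(F,B)<0$. Let $T$ be the dual of $\Omega(F,B)$ and put $\mathcal F=S^\perp\subset T$. Then
$$\mu_{\min}(\mathcal F)>0=\mu_{\max}(T/\mathcal F).$$

The Lie bracket induces a linear map $\mathcal F\otimes\mathcal F\to T/\mathcal F$. We check that it does not decrease weights. Fix $P$, with uniformizer $y$, and put $b=b_P$. Regular vector fields have weight at least $-b$, and those tangent to $P$ have weight at least $0$. Choose an $R_P$-basis $\xi_1,\xi_2,\dots$ of the regular fields in $\mathcal F$ such that $\xi_i(y)=0$ for $i\ge2$.

* If $\xi_1$ is tangent to $P$, this basis is orthonormal and all brackets are tangent to $P$.
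* Otherwise $y^b\xi_1,\xi_2,\dots$ is orthonormal. The fields $y^b[\xi_1,\xi_j]$ and $[\xi_i,\xi_j]$, for $i,j\ge2$, have weight at least $0$.

By the slope inequality, the bracket map vanishes. So $\mathcal F$ is a foliation.

Replacing $B$ by $0$ can only raise the weights on $T$. Hence $\mathcal F$ has positive minimal slope in the ordinary sense, on $W$ and with respect to $\alpha$. Its leaves are therefore algebraic, so there is a nonconstant $g\in\mathbb C(F)$ with $dg\in S$.

Choose a prime divisor $Q$ with $\operatorname{ord}_Qg\ne0$. The weight $\nu_{Q,b}(dg/g)=b-1$ is strictly increasing in $b$. Choose an effective Cartier divisor $C\ge Q$. For small $\eta>0$ the pair $(F,B+\eta C)$ still satisfies the assumptions of (b), but $\deg_{B+\eta C}S>\deg_BS=0$. This is a contradiction.

(d) Suppose that $0\ne S\subset\mathcal A(F,B,N)$ has degree at least $0$. By (c), $S\cap\Omega(F,B)$ has negative degree unless it is zero. The quotient of $S$ by this intersection embeds in the trivial weighted sheaf, so it has degree at most $0$. It follows that $S$ is spanned by a vector $\lambda+\omega$ of weight $0$ at every $P$.

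Then $\omega+n_P\,dy/y$ has nonnegative weight at $P$. Since $b_P<1$, it is regular along $P$. So $\omega$ has logarithmic poles with residues $-n_P$. The residue theorem on a general complete intersection curve gives $\deg N=0$, a contradiction. ∎

## 4. A maximum principle

Let $R$ be the local ring of an $n$-dimensional variety at a smooth point of codimension two. Let $u,y$ be regular parameters, and let $x_3,\dots,x_n\in R$ lift a transcendence basis of the residue field. Put
$$\theta_1=u\partial_u,\qquad\theta_2=\partial_y,\qquad\theta_j=\partial_{x_j}\quad(j\ge3).$$
For a rational $m$-tensor $\sigma$ and $I\in\{1,\dots,n\}^m$, write $\sigma_I=\sigma(\theta_{I_1},\dots,\theta_{I_m})$. Let $|I|$ be the number of entries of $I$ equal to $2$.

**Lemma 4.1.** *Let $\Theta=\sum b_DD$ be an effective $\mathbb Q$-divisor on $\operatorname{Spec}R$ not containing $\{u=0\}$, whose restriction to $\{u=0\}$ has multiplicity $\beta<1$. Assume that $\nu_{D,b_D}(\sigma)\ge0$ for all prime divisors $D\ne\{u=0\}$.*

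*Let $\mathcal I$ be a set of multi-indices that is stable under replacing an entry by $2$. Let $q\in\mathbb Z$ satisfy $\operatorname{ord}_u\sigma_I\ge q$ for all $I\in\mathcal I$. Then*
$$\operatorname{ord}_y\big((u^{-q}\sigma_I)|_{u=0}\big)\ge-\beta|I|\qquad\text{for all }I\in\mathcal I .$$

*Proof.* We may assume that some $\sigma_I$ with $I\in\mathcal I$ is nonzero. Zero coefficients are omitted below.

*Step 1: Puiseux expansions.* Let $\kappa$ be an algebraic closure of $\mathbb C(x_3,\dots,x_n)$. Embed $R$ in $\kappa[[u,y]]$, compatibly with the $\theta_j$. By the theorems of Weierstrass and Puiseux, every nonzero $g\in\operatorname{Frac}\kappa[[u^{1/N},y]]$ factors as
$$g=\text{unit}\cdot u^c\prod_a(y-a)^{n_a(g)},$$
where $a$ runs over Puiseux series in $u$ of positive order. For such a series $\phi$ and a real number $\rho\ge0$, put
$$v_{\phi,\rho}(g)=c+\sum_an_a(g)\min\{\rho,\operatorname{ord}(\phi-a)\}.$$
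This is the monomial valuation with $v(u)=1$ and $v(y-\phi)=\rho$.

Let $g\in R$ be the equation of a component $D$ of $\Theta$. The functions $u,x_3,\dots,x_n$ are algebraically independent on $D$. So $(g,u,x_3,\dots,x_n)$ are coordinates at $D$, the derivative $\partial_yg$ does not vanish on $D$, and the roots $a$ of $g$ are simple. Put $b_a=b_D$ for these roots, and $b_a=0$ for series that are not roots of any component. Let $S$ be the finite set consisting of all these roots and of $0$. Then $\sum b_a=\beta$, so
$$w(\phi,\rho):=\sum_ab_a\min\{\rho,\operatorname{ord}(\phi-a)\}\le\beta\rho .$$

For $\phi\in S$, put $\theta_j^\phi=\theta_j+\theta_j(\phi)\partial_y$, and define $\sigma_I^\phi$ using these fields. For $j\neq2$, the field $\theta_j^\phi$ is tangent to $\{y=\phi\}$. The hypothesis on $\sigma$ therefore gives
$$n_a(\sigma_I^\phi)\ge0\quad(a\notin S),\qquad n_\phi(\sigma_I^\phi)+|I|\,b_\phi\ge0.\tag{4.1}$$

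*Step 2: comparison of frames.* On $S\times[0,\infty)$ define
$$\Psi(\phi,\rho)=\min_{I\in\mathcal I}\big\{v_{\phi,\rho}(\sigma_I^\phi)+|I|\,w(\phi,\rho)\big\}.$$
We have $\theta_j^\phi=\theta_j^\psi+\theta_j(\phi-\psi)\partial_y$ and $\operatorname{ord}\theta_j(\phi-\psi)\ge\operatorname{ord}(\phi-\psi)$. So $\sigma_I^\phi$ is a sum of terms $c_J\sigma_J^\psi$, where $J$ arises from $I$ by replacing some entries by $2$, and
$$\operatorname{ord}c_J\ge(|J|-|I|)\operatorname{ord}(\phi-\psi).$$
Consequently, for $I\in\mathcal I$,
$$v_{\psi,\rho}(\sigma_I^\phi)+|I|\,w(\psi,\rho)\ge\Psi(\psi,\rho)\qquad\text{if }\operatorname{ord}(\phi-\psi)\ge w(\psi,\rho).\tag{4.2}$$
Taking $\psi=0$ and $\rho=0$ shows that $\Psi(\phi,0)\ge q$ for all $\phi\in S$.

*Step 3: the minimum of $\Psi$ is attained at $\rho=0$.* Each function $\Psi(\phi,\cdot)$ is continuous and piecewise affine. By (4.1), it is nondecreasing for large $\rho$. So $\Psi$ attains its minimum $\Psi_0$. Choose a minimizer $(\phi,\rho)$ with $\rho$ as small as possible, and suppose that $\rho>0$.

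Choose $I$ computing $\Psi(\phi,\rho)$. Put $m_a=n_a(\sigma_I^\phi)+|I|b_a$ and
$$h(\psi,\rho')=v_{\psi,\rho'}(\sigma_I^\phi)+|I|\,w(\psi,\rho')=c+\sum_am_a\min\{\rho',\operatorname{ord}(\psi-a)\}.$$
The closed ball $\{a:\operatorname{ord}(a-\phi)\ge\rho\}$ is a disjoint union of open balls $\{a:\operatorname{ord}(a-\psi)>\rho\}$. We claim that $\sum m_a\ge0$ over each of these open balls.

If the open ball misses $S$, this follows from (4.1). Otherwise, choose its centre $\psi$ in $S$. For $\rho'$ slightly larger than $\rho$, we have
$$w(\psi,\rho')\le\beta\rho'\le\rho\le\operatorname{ord}(\phi-\psi).$$
By (4.2), $h(\psi,\rho')\ge\Psi_0=h(\psi,\rho)$. So the right derivative of $h(\psi,\cdot)$ at $\rho$ is nonnegative. That derivative is the sum in question, which proves the claim.

The left derivative of $h(\phi,\cdot)$ at $\rho$ is the sum of the $m_a$ over the closed ball, so it is also nonnegative. Hence $\Psi(\phi,\rho')\le h(\phi,\rho')\le\Psi_0$ for $\rho'$ slightly smaller than $\rho$. This contradicts the choice of $\rho$.

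*Step 4: conclusion.* We have shown that $\Psi\ge q$. In particular, $v_{0,\rho}(\sigma_I)+|I|\beta\rho\ge q$ for $I\in\mathcal I$. If $\operatorname{ord}_u\sigma_I=q$ and $\rho$ is small, then
$$v_{0,\rho}(\sigma_I)=q+\rho\operatorname{ord}_y\big((u^{-q}\sigma_I)|_{u=0}\big),$$
and the assertion follows. If $\operatorname{ord}_u\sigma_I>q$, there is nothing to prove. ∎

## 5. The leading term along an exceptional divisor

In this section, $f\colon X'\to X$ is a projective birational morphism of normal quasi-projective varieties, and $H$ is very ample on $X'$. The pair $(X',\Delta')$ is dlt, and all components of $\lfloor\Delta'\rfloor$ are $\mathbb Q$-Cartier. We write $b_D$ for the coefficients of $\Delta'$.

Let $E$ be an $f$-exceptional component of $\lfloor\Delta'\rfloor$. Then $E$ is normal, and $(K_{X'}+\Delta')|_E=K_E+\Delta_E$ with $(E,\Delta_E)$ lc. This pair is klt if $(X',\Delta')$ is plt [Ko, Chapter 4].

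Let $r=\dim f(E)\le n-2$. Choose functions $z_1,\dots,z_r$ on $X$, regular at the generic point of $f(E)$, that lift a transcendence basis of $\mathbb C(f(E))$.

Let $F$ be a component of the geometric generic fibre of $E\to f(E)$, and put $B=\Delta_E|_F$. Then $F$ is a normal projective variety of positive dimension over a field abstractly isomorphic to $\mathbb C$, so §3 applies to it. Every prime divisor of $F$ lies, without ramification, over a prime divisor of $E$ that dominates $f(E)$. We use the same letter $P$ for both.

### The logarithmic cotangent bundle along $F$

Choose $t\in K$ with $\operatorname{ord}_Et=1$. Write $\operatorname{div}t=E+\Gamma$ and $N=\Gamma|_F=\sum n_PP$. Thus $\deg N=-\deg E|_F$.

Let $\mathcal E=\Omega_{R_E}(\log E)\otimes_{R_E}k(F)$, where $k(F)$ is the function field of $F$, and let $\lambda\in\mathcal E$ be the class of $dt/t$. We make $\mathcal E$ a weighted sheaf by declaring
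$$\lambda-n_P\frac{dy_P}{y_P},\qquad y_P^{-b_P}dy_P,\qquad dx_3,\dots,dx_n$$
orthonormal at $P$. Here $b_P$ is the coefficient of $P$ in $\Delta_E$, and $(y_P,x_3,\dots,x_n)$ are coordinates at $P$ on $E$. We take the $z_i$ among the $x_j$.

The $dz_i$ span a trivial weighted subsheaf of $\mathcal E$, and the quotient is
$$\mathcal A:=\mathcal A(F,B,N).$$

**Lemma 5.1.** *Some neighbourhood of the generic point of $P$ in $X'$ has a finite cover $X^\sharp$, étale in codimension one, with the following properties. At a point $P^\sharp$ over the generic point of $P$, the variety $X^\sharp$ is smooth, with regular parameters $u,y$. The divisor $E$ pulls back to $E^\sharp=\{u=0\}$, and $\Delta'$ pulls back to $E^\sharp+\Theta$. If $\beta$ is the multiplicity of $\Theta|_{E^\sharp}$ at $P^\sharp$, then one of the following holds:*

(i) *the cover is trivial, $\Theta=\{y=0\}$ and $\beta=1$;*

(ii) *$\beta<1$, and $E$ is the only component of $\lfloor\Delta'\rfloor$ containing $P$.*

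*In both cases, $du/u,\ y^{-\beta}dy,\ dx_3,\dots,dx_n$ restrict to an orthonormal frame of $\mathcal E$ at $P$.*

*Proof.* If $P$ lies in a second component of $\lfloor\Delta'\rfloor$, then the pair is snc at the generic point of $P$ [Ko, Theorem 4.16]. This gives (i).

Otherwise the pair is plt there, and we take the index one cover of $E$. The pulled-back pair is plt, so $E^\sharp$ is normal [KM, 5.20 and 5.51]. Thus $E^\sharp$ is Cartier and is smooth at $P^\sharp$. Hence $X^\sharp$ is smooth at $P^\sharp$, and adjunction gives $\beta<1$.

Let $e$ be the ramification index of $E^\sharp\to E$ at $P^\sharp$. The divisor $K_{E^\sharp}+\Theta|_{E^\sharp}$ is the pull-back of $K_E+\Delta_E$, so $1-\beta=e(1-b_P)$. By (W1), we may replace $y_P^{-b_P}dy_P$ by $y^{-\beta}dy$ in the frame.

Finally, write $t=uh$. Then $h|_{E^\sharp}$ has order $en_P$ at $P^\sharp$. So $du/u=\lambda-dh/h$ differs from $\lambda-n_P\,dy_P/y_P$ by a form on $E^\sharp$ that is regular at $P^\sharp$. ∎

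### The basic inequality

Call a logarithmic vector field at $E$ *vertical* if it annihilates $z_1,\dots,z_r$. For $\sigma\in\Omega_K^{\otimes m}$ and $0\le\ell\le m$, put
$$q_\ell(\sigma)=\min\operatorname{ord}_E\sigma(\xi_1,\dots,\xi_m).$$
The minimum runs over logarithmic fields $\xi_i$ of which at least $\ell$ are vertical. Put $q_{m+1}=\infty$. Then $\nu_E(\sigma)=q_0\le q_1\le\cdots\le q_{m+1}$.

**Proposition 5.2.** *Let $M$ be an integral divisor supported on $\lfloor\Delta'\rfloor-E$. Assume that $\nu_{D,b_D}(\sigma)\ge-\operatorname{mult}_DM$ for all prime divisors $D\ne E$ of $X'$. If $q:=q_\ell(\sigma)<q_{\ell+1}(\sigma)$, then*
$$\deg(qE-M)|_F\le\ell\,\mu_{\max}(\mathcal A).$$

*Proof.* Choose logarithmic fields $\partial_1,\dots,\partial_r$ with $\partial_iz_j=\delta_{ij}$. Together with the vertical fields, they generate all logarithmic fields.

Insert fields $\partial_i$ into $m-\ell$ slots of $t^{-q}\sigma$, restrict the remaining slots to vertical fields, and reduce modulo $t$. This gives an element $s\in\mathcal A^{\otimes\ell}$. Since $q_\ell<q_{\ell+1}$, some choice of slots and indices gives $s\ne0$. For the same reason, $s$ does not change when vertical fields are added to the $\partial_i$. We may therefore compute $s$ in the coordinates of Lemma 5.1.

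We claim that
$$\nu_P(s)\ge-\operatorname{mult}_P(q\Gamma+M)|_F\qquad\text{for all }P.\tag{5.1}$$
Write $t=uh$. The factor $h^{-q}$ contributes $-qn_P$ to the weight, so it remains to bound the coefficients of $u^{-q}\sigma$ with at least $\ell$ vertical entries.

In case (i), let $c$ be the multiplicity of $M$ along $\{y=0\}$. In the frame $du/u,dy/y,dx_j$, the relevant coefficients of $u^{-q}y^c\sigma$ are regular in codimension one, hence regular at $P$. This gives (5.1).

In case (ii), $M$ vanishes near $P$. The field $\partial_y$ is vertical, so Lemma 4.1 applies to the set $\mathcal I$ of multi-indices with at least $\ell$ vertical entries. Its conclusion is (5.1).

Now multiply (5.1) by $\deg P$, sum over $P$, and use (3.1) and $\Gamma\sim-E$. ∎

We also need a standard form of the negativity lemma.

**Lemma 5.3.** *Let $\Pi\ne0$ be an effective $f$-exceptional divisor supported on $\lfloor\Delta'\rfloor$. Then $\deg\Pi|_F<0$ for some component $E$ of $\Pi$ and its fibre $F$.*

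*Proof.* Let $r$ be the largest dimension of the image of a component of $\Pi$. Cut $X'$ by the pull-backs of $r$ general hyperplane sections of $X$, and then by $n-2-r$ general members of $|H|$. This gives a normal surface $S$, birational to its image, on which $\Pi|_S$ is nonzero, effective and contracted. So $(\Pi|_S)^2<0$. Hence $\Pi\cdot(E\cap S)<0$ for some component $E$, and this number is a positive multiple of $\deg\Pi|_F$. ∎

## 6. Proof of Theorem A and its corollaries

In the next two propositions, $f$ and $(X',\Delta')$ are as in §5, and $\sigma\ne0$ is a global section of $\mathcal T^m(X,f_*\Delta')$.

**Proposition 6.1.** *Assume that every $f$-exceptional divisor lies in $\lfloor\Delta'\rfloor$ and that $-(K_{X'}+\Delta')$ is $f$-nef. Then $\sigma$ is $\Delta'$-adapted.*

*Proof.* Let $\Pi=\sum\max\{0,-\nu_E(\sigma)\}\,E$, summed over the exceptional divisors. Suppose that $\Pi\ne0$, and choose $E$ as in Lemma 5.3. Put $q=\nu_E(\sigma)<0$ and $M=\Pi+qE$. Let $\ell$ be the largest index with $q_\ell=q$.

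Proposition 3.1(b) gives $\mu_{\max}(\mathcal A)\le0$. Proposition 5.2 then gives $\deg(-\Pi)|_F\le0$, a contradiction. ∎

**Proposition 6.2.** *Assume that $(X',\Delta')$ is plt, that $E=\lfloor\Delta'\rfloor$ is the only $f$-exceptional divisor, and that $-E$ and $-(K_{X'}+\Delta')$ are $f$-ample. Then there is $\epsilon>0$, independent of $m$ and $\sigma$, such that*
$$q_\ell(\sigma)\ge\epsilon\ell\qquad\text{for all }\ell .$$
*In particular, $\nu_{E,1-\eta}(\sigma)\ge0$ for rational $0\le\eta\le\min\{\epsilon,1\}$.*

*Proof.* By Proposition 3.1(d), the number $\epsilon=\mu_{\max}(\mathcal A)/\deg(E|_F)$ is positive. If $q_\ell<\infty$, let $\ell'\ge\ell$ be the largest index with $q_{\ell'}=q_\ell$. Proposition 5.2 with $M=0$ gives $q_\ell\ge\epsilon\ell'\ge\epsilon\ell$.

In coordinates at $E$ that include the $z_i$, the field $t\partial_t$ is vertical. So a term of $\sigma$ with $\ell$ factors $dt/t$ has a coefficient of order at least $\epsilon\ell$. This gives the last assertion. ∎

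### Proof of Theorem A

We prove the following valuative statement.

> **(A′)** For every prime divisor $E$ over $X$ there is $b\le1$, with $b<1$ if the centre of $E$ is not contained in $\operatorname{Nklt}$, such that $\nu_{E'/E,b}(\sigma)\ge0$ for every quasi-cover $Y\to X$, every adapted tensor $\sigma$ on $Y$, and every prime divisor $E'$ over $Y$ lying above $E$.

This implies Theorem A. Indeed, we may increase $b$ to the form $1-1/k$, and open subsets of quasi-covers are quasi-covers. The reverse inclusion of sheaves is clear.

Replace $X$ by an affine neighbourhood of the generic point of the centre of $E$. If that centre is not contained in $\operatorname{Nklt}$, choose the neighbourhood to be klt. By Lemma 2.1, applied at the generic point of the centre of $E'$, it suffices to treat $\sigma\in H^0(X,\mathcal T^m(X,\Delta))$ for all $m$.

Choose a projective log resolution $X_0\to X$ on which $E$ appears. Let $\Delta_0$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. Since $(X,\Delta)$ is lc, $K_{X_0}+\Delta_0$ is $\mathbb Q$-linearly equivalent over $X$ to an effective exceptional divisor. By [Bi, Theorem 1.8], an MMP with ample scaling over $X$ terminates and contracts that divisor. We obtain a sequence
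$$(X_0,\Delta_0)\dashrightarrow(X_1,\Delta_1)\dashrightarrow\cdots\dashrightarrow(X_k,\Delta_k)\longrightarrow X .$$
All the pairs $(X_i,\Delta_i)$ are $\mathbb Q$-factorial and dlt, and $K_{X_k}+\Delta_k$ is the pull-back of $K_X+\Delta$.

*The lc case.* Proposition 6.1 applies to $X_k\to X$ and to every divisorial contraction in the sequence. Flips are isomorphisms in codimension one, so they preserve adapted tensors. By descending induction, $\sigma$ is $\Delta_0$-adapted. This proves (A′) with $b=1$.

*The klt case.* Now $X_k\to X$ is small and $\lfloor\Delta_k\rfloor=0$. Put $\Delta_i^\eta=\Delta_i-\eta\lfloor\Delta_i\rfloor$. We show by descending induction on $i$ that, for all sufficiently small $\eta>0$, all $\sigma$ of all degrees are $\Delta_i^\eta$-adapted. This is clear for $i=k$, and flips cause no change.

Let $X_i\to X_{i+1}$ contract a divisor $G$. For small $\eta>0$, the pair $(X_i,\Delta_i^\eta+\eta G)$ is dlt with reduced part $G$, so it is plt. The negative of its log canonical divisor is ample over $X_{i+1}$, and so is $-G$.

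Fix such an $\eta$ for which the inductive hypothesis holds on $X_{i+1}$. Proposition 6.2 gives $\epsilon>0$, independent of $\sigma$. Then every $\sigma$ is $\Delta_i^{\eta'}$-adapted for all $\eta'\le\min\{\eta,\epsilon\}$. The case $i=0$ proves (A′) with $b<1$. ∎

### Proof of Corollary B

Apply (A′) and (W2) to each prime divisor of $\tilde Y$. ∎

### Proof of Corollary D

Choose a projective resolution $\tilde Y\to Y$ and an snc divisor $\Sigma$ containing the exceptional locus and the preimage of $\Delta$. Let $\tilde{\mathcal L}\subset\Omega^p_{\tilde Y}(\log\Sigma)$ be the saturated line bundle defined by $\mathcal L$. Then $\tilde{\mathcal L}^m$ is saturated in $\Omega^1_{\tilde Y}(\log\Sigma)^{\otimes mp}$. So (A′) gives $H^0(Y,\mathcal L_m)\subset H^0(\tilde Y,\tilde{\mathcal L}^m)$. The classical Bogomolov–Sommese theorem [EV, Corollary 6.9] says that $\kappa(\tilde{\mathcal L})\le p$. ∎

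## 7. Pull-back: proof of Theorem C

Let $y$ be a scheme point of a normal variety $Y$. Call a rational tensor $\tau$ *small at $y$* if $\nu_G(\tau)>0$ for every prime divisor $G$ over $Y$ with centre $\overline{\{y\}}$. At the generic point of $Y$, only $0$ is called small.

A Kähler tensor $\omega\in\Omega_{\mathcal O_{Y,y}}^{\otimes m}$ has an image $\omega(y)\in\Omega_{\kappa(y)/\mathbb C}^{\otimes m}$, and
$$\omega\text{ is small at }y\iff\omega(y)=0.\tag{7.1}$$
Indeed, the kernel of $\Omega_{\mathcal O_{Y,y}}\to\Omega_{\kappa(y)}$ is generated by $\mathfrak m_y\Omega_{\mathcal O_{Y,y}}$ and by the forms $dg=g\cdot dg/g$ with $g\in\mathfrak m_y$. All of these are small. Conversely, the map $\Omega_{\kappa(y)}\otimes\mathbb C(G)\to\Omega_{R_G}(\log G)\otimes\mathbb C(G)$ is injective.

**Proposition 7.1.** *Let $\sigma$ be an adapted tensor on a quasi-cover $Y$ of an lc pair $(X,\Delta)$. Let $y\in Y$, and assume that $x=\gamma(y)\notin\operatorname{Nklt}$. Then $\sigma-\omega$ is small at $y$ for some Kähler tensor $\omega$ at $y$.*

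*Proof.* We may assume that $(X,\Delta)$ is affine and klt, that $m\ge1$, and that $x$ is not the generic point. Let $z_1,\dots,z_r\in\mathcal O_{X,x}$ lift a transcendence basis of $\kappa(x)$. Write $dz_I$ for the tensor products of the $dz_i$.

*Step 1: the case $Y=X$.* If $x$ has codimension one, the assertion follows from $b_D<1$: the terms containing $dt/t$ are small, and the others are Kähler.

Otherwise, after shrinking $X$ around $x$, take a plt blow-up $f\colon X'\to X$ with centre $\overline{\{x\}}$. This is a morphism as in Proposition 6.2, with $\Delta'=f_*^{-1}\Delta+E$ and $f(E)=\overline{\{x\}}$. Its existence is [Xu, Lemma 1], and the construction is the same at a non-closed point. By tie-breaking, one enlarges $\Delta$ to an lc boundary with a unique lc place $E$, centred at $x$. One then extracts $E$ and passes to the ample model of $-E$, using [BCHM].

Proposition 6.2 gives $q_0(\sigma)\ge0$ and $q_1(\sigma)\ge1$. By (5.1) with $\ell=q=0$, the restrictions to $E$ of the coefficients of the $dz_I$ have no poles on $F$. The fibre $E_x=f^{-1}(x)_{\mathrm{red}}$ is proper and geometrically connected, so these restrictions lie in $\kappa(x)$. Lifting them to $\mathcal O_{X,x}$ gives a Kähler tensor $\omega$ with $\nu_E(\sigma-\omega)\ge1$.

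Let $g$ be a local equation of a Cartier multiple $aE$. Then $g^{-1}(\sigma-\omega)^{\otimes a}$ is adapted for the lc pair $(X',\Delta')$ near $f^{-1}(x)$. By (A′), every divisor $G$ centred at $x$ satisfies $\nu_G(\sigma-\omega)\ge\operatorname{ord}_G(E)>0$.

*Step 2: the general case.* Let $G$ be a divisor centred at $x$, with coordinates that include the $z_i$. By Step 1 and (7.1), every adapted tensor on $X$ has the following property: in the logarithmic frame at $G$, all coefficients other than those of the $dz_I$ vanish along $G$. By Lemma 2.1, $\sigma$ has the same property along every divisor centred at $y$.

Choose a resolution $\mu\colon\tilde Y\to Y$ such that the exceptional locus, the preimage of $\Delta$ and the preimage of $\overline{\{y\}}$ are divisors whose union $\Sigma$ is snc. By (A′), $\sigma$ is a section of $\mathcal V=\Omega^1_{\tilde Y}(\log\Sigma)^{\otimes m}$.

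Let $\Phi=\mu^{-1}(y)_{\mathrm{red}}$. The $z_i$ are algebraically independent in the residue field of every point of $\Phi$. So the $dz_I$ span a trivial subbundle of $\mathcal V|_\Phi$. We have just seen that $\sigma|_\Phi$ lies in this subbundle at the generic points of $\Phi$, hence everywhere.

The coefficients of $\sigma|_\Phi$ therefore lie in $H^0(\Phi,\mathcal O_\Phi)=\kappa(y)$. Lifting them gives a Kähler tensor $\omega$ such that the section $\sigma-\omega$ of $\mathcal V$ vanishes on $\Phi$. Logarithmic forms have nonnegative weight $\nu_G$ at every divisor $G$ over $\tilde Y$, so $\sigma-\omega$ is small at $y$. ∎

Define $\sigma(y):=\omega(y)$. By (7.1), this does not depend on $\omega$. The assignment is $\mathcal O_{Y,y}$-linear and commutes with tensor products and permutations. So it sends forms to forms and respects wedge products.

*Proof of Theorem C.* Let $\sigma$ be an adapted $p$-form, and let $\zeta$ be the generic point of $Z$. Define the rational form $\varphi^*\sigma$ to be the image of $\sigma(\varphi(\zeta))$ in $\Omega^p_{\mathbb C(Z)}$.

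Take $\mu\colon\tilde Y\to Y$ as in Corollary B, and let $\tilde\sigma$ be the logarithmic extension of $\sigma$. Let $\tilde y\notin\tilde\Sigma$ lie over $y$. A tensor that is small at $y$ is small at $\tilde y$. So (7.1) shows that
$$\tilde\sigma(\tilde y)\text{ is the image of }\sigma(y).\tag{7.2}$$

Choose a proper, surjective, generically finite morphism $Z_1\to Z$ such that $\varphi$ lifts to $\psi\colon Z_1\to\tilde Y$. We may take $Z_1$ smooth and the preimage $\Sigma_1$ of $\Sigma$ snc. By (7.2), $\varphi^*\sigma$ pulls back to $\psi^*\tilde\sigma$, which is a section of $\Omega^p_{Z_1}(\log\Sigma_1)$. Being regular or logarithmic descends along $Z_1\to Z$ [GKK, Corollary 2.12]. Hence $\varphi^*\sigma$ is a section of $\Omega^p_Z(\log\Sigma)$.

Finally, let $z\in Z\setminus\Sigma$ and choose a point $z_1\in Z_1$ over it. By (7.2), the forms $(\varphi^*\sigma)(z)$ and $\sigma(\varphi(z))$ have the same image in $\Omega^p_{\kappa(z_1)}$. Differential forms inject under field extensions in characteristic zero, so $(\varphi^*\sigma)(z)$ is the image of $\sigma(\varphi(z))$. This proves functoriality in $(Z,\Sigma)$. ∎

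## 8. Differential operators: proof of Theorem E

Since $K_X$ is $\mathbb Q$-Cartier, $X$ has a log canonical model [OX, Theorem 1.1]. This is a projective birational model that is lc with its reduced exceptional divisor and has relatively ample log canonical divisor.

Passing to a crepant dlt model of it, as in §6, gives $f\colon X'\to X$ with reduced exceptional divisor $\Delta'=\sum E_i$. The pair $(X',\Delta')$ is $\mathbb Q$-factorial and dlt, and $K_{X'}+\Delta'$ is $f$-nef.

Let $A(G)$ denote the log discrepancy of a divisor $G$ with respect to $X$. Then
$$\mathcal J(X)=\{g\in R:\ \operatorname{ord}_{E_i}g>-A(E_i)\text{ for all }i\}.\tag{8.1}$$
Indeed, $\mathcal J(X)$ is defined by these inequalities for all divisors over $X$. If they hold for the $E_i$, then
$$\sum(1-A(E_i))E_i-\operatorname{div}g\le(1-\eta)\Delta'$$
for some $\eta>0$. Since $(X',(1-\eta)\Delta')$ is klt, they then hold for all divisors.

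Let $\delta\ne0$ be a differential operator on $R$. It extends uniquely to $K$ and to finite extensions of $K$. For $E=E_i$, let $\mathcal D_E$ be the ring generated by $R_E$ and the logarithmic vector fields. It is a free left $R_E$-module on the monomials in $t\partial_t,\partial_{x_2},\dots,\partial_{x_n}$, and it preserves every ideal $t^aR_E$. By (8.1), it suffices to show that $\delta\in\mathcal D_{E_i}$ for all $i$.

Let $\nu_E(\delta)$ be the largest integer $q$ with $t^{-q}\delta\in\mathcal D_E$, and put
$$\Pi=\sum_i\max\{0,-\nu_{E_i}(\delta)\}\,E_i .$$
Suppose that $\Pi\ne0$. Choose $E$ as in Lemma 5.3, and put $q=\nu_E(\delta)$ and $M=\Pi+qE$.

The class of $t^{-q}\delta$ in $\mathcal D_E/t\mathcal D_E$ is nonzero. Let $j$ be its order, and let
$$0\ne s\in\operatorname{Sym}^j\mathcal E^*\subset(\mathcal E^*)^{\otimes j}$$
be its principal symbol.

We check that $s$ satisfies (5.1). Since $\Delta'$ is reduced, Lemma 5.1 gives either $\Theta=0$ and $\beta=0$, or $\Theta=\{y=0\}$ and $\beta=1$. Let $c$ be the multiplicity of $M$ along $\{y=0\}$, so that $c=0$ in the first case. Expand $u^{-q}y^c\delta$ in monomials in $u\partial_u,\ y^\beta\partial_y,\ \partial_{x_3},\dots,\partial_{x_n}$. The cover $X^\sharp$ is étale in codimension one, so the coefficients are regular in codimension one, hence regular at $P^\sharp$. These fields are dual to an orthonormal frame of $\mathcal E$, and (5.1) follows.

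The divisor $K_F+B$ is nef. The weighted sheaf $\mathcal E$ is built by extensions from $\Omega(F,B)$ and trivial weighted sheaves. So Proposition 3.1(a) gives $\mu_{\min}(\mathcal E)\ge0$. By (5.1) and (3.1),
$$0<\deg(-\Pi)|_F=\deg(qE-M)|_F\le j\,\mu_{\max}(\mathcal E^*)\le0,$$
a contradiction. Thus $\delta$ preserves $\mathcal J(X)$.

The ideal $\mathcal J(X)$ is nonzero. If $R$ is a simple module over its ring of differential operators, then $\mathcal J(X)=R$, which means that $X$ is klt. ∎
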